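\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\title{On packing two graphs of small Ore-degree:\\ a proof of a conjecture of Kostochka and Yu}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In 1978, Sauer and Spencer proved that two $n$-vertex graphs pack if $\Delta(G_1)\Delta(G_2)<n/2$. In 2007, Kostochka and Yu conjectured that $\sigma(G_1)\sigma(G_2)<2n$ already suffices, where $\sigma(G):=\max_{uv\in E(G)}(d(u)+d(v))$ is the Ore-degree, and they proved that $\sigma(G_1)\Delta(G_2)<n$ does. We prove their conjecture for all $n$. It is a consequence of a stronger theorem whose hypothesis compares one edge of $G_1$ with one edge of $G_2$. We also show that as both Ore-degrees grow, $2n$ may be replaced by $(4-o(1))n$, which is best possible.
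\end{abstract}

\section{Introduction}

Two $n$-vertex graphs $G_1$ and $G_2$ \emph{pack} if some bijection from $V(G_1)$ to $V(G_2)$ maps no edge of $G_1$ to an edge of $G_2$. Equivalently, the complement of $G_2$ contains a copy of $G_1$. A basic theorem of Sauer and Spencer~\cite{SS} states that $G_1$ and $G_2$ pack whenever $\Delta(G_1)\Delta(G_2)<n/2$. The \emph{Ore-degree} of a graph $G$ is $\sigma(G)=\max_{uv\in E(G)}(d(u)+d(v))$, taken to be $0$ if $G$ has no edges. Clearly $\sigma(G)\le2\Delta(G)$. Kostochka and Yu (see~\cite{KY1,Survey}) proposed that each maximum degree in the Sauer--Spencer theorem can be replaced by half the Ore-degree.

\begin{conj}\label{conj:SS}
If $G_1$ and $G_2$ are $n$-vertex graphs with $\sigma(G_1)\sigma(G_2)<2n$, then $G_1$ and $G_2$ pack.
\end{conj}

The inequality cannot be relaxed. Let $n$ be even, let $G_1$ be a perfect matching and let $G_2=K_{r,n-r}$ with $r$ odd. Then $\sigma(G_1)\sigma(G_2)=2n$, while the complement of $G_2$ consists of two odd cliques and so has no perfect matching.

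In 2007, Kostochka and Yu~\cite{KY2} carried out the replacement for one of the two graphs.

\begin{theorem}\label{thm:KY}
If $G_1$ and $G_2$ are $n$-vertex graphs with $\sigma(G_1)\Delta(G_2)<n$, then $G_1$ and $G_2$ pack.
\end{theorem}

This gives Conjecture~\ref{conj:SS} with $n$ in place of $2n$, and we know of no better general bound. The conjecture is recorded as open by Csaba and Nagy-Gy\"orgy~\cite{CN}.

For large degrees more should be true. Bollob\'as and Eldridge~\cite{BE} and Catlin~\cite{Cat} conjectured that $G_1$ and $G_2$ pack if $(\Delta(G_1)+1)(\Delta(G_2)+1)\le n+1$. Kaul, Kostochka and Yu~\cite{KKY} proved this with $0.6n+1$ on the right when both maximum degrees are at least $300$. Recently Lin and Yang~\cite{LY} proved it when $\Delta(G_1)$ is bounded and $n$ is large. In 2009, Kun~\cite{Kun} announced an asymptotic version, and also a proof for large $n$; to our knowledge neither has appeared. Kostochka and Yu~\cite{KY1} proposed an Ore-type strengthening here as well (see~\cite{CN} for work on the case $\sigma(G_1)\le5$).

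\begin{conj}\label{conj:BEC}
If $G_1$ and $G_2$ are $n$-vertex graphs with $(\frac12\sigma(G_1)+1)(\Delta(G_2)+1)\le n+1$, then $G_1$ and $G_2$ pack.
\end{conj}

\subsection{Main Results}

Sauer and Spencer repair a faulty bijection by exchanging two vertices. An exchange can be obstructed by a walk of length two that uses one edge of each graph, so the proof comes down to counting these walks. Under an Ore-degree condition the middle vertex of a walk may have degree close to $\sigma$ instead of $\sigma/2$, and a factor of two is lost.

Faron and Postle~\cite{FP} met a similar difficulty when bounding cliques in the square of a line graph. Their idea is that a degree which cannot be controlled by itself can be traded against the degree at the other end of an edge. Counting from a vertex of extremal degree $d$, they obtain bounds of the form $d(\sigma-d)\le\sigma^2/4$. A similar trade-off appears in our proof. We choose the unplaced vertices $u\in V(G_1)$ and $p\in V(G_2)$ to be of smallest degree over all optimal partial packings. This choice lets us discount the walks that end at vertices of still smaller degree, and the count becomes
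\[
d(u)\bigl(\sigma(G_2)-d(p)\bigr)+d(p)\bigl(\sigma(G_1)-d(u)\bigr).
\]
In fact the argument only ever compares one edge of each graph, and so it proves the following local result.

\begin{theorem}\label{thm:local}
Let $G_1$ and $G_2$ be $n$-vertex graphs. Suppose that
\[
d(x)d(y')+d(x')d(y)<n
\]
for all $xx'\in E(G_1)$ and $yy'\in E(G_2)$ with $d(x)\le d(x')$ and $d(y)\le d(y')$. Then $G_1$ and $G_2$ pack.
\end{theorem}

The example after Conjecture~\ref{conj:SS} shows that Theorem~\ref{thm:local} is tight. The theorem settles that conjecture.

\begin{cor}\label{cor:SS}
If $G_1$ and $G_2$ are $n$-vertex graphs with $\sigma(G_1)\sigma(G_2)<2n$, then $G_1$ and $G_2$ pack.
\end{cor}

\begin{proof}
For edges $xx'$ and $yy'$ as in Theorem~\ref{thm:local}, the quantity $2\bigl(d(x)d(y')+d(x')d(y)\bigr)$ equals
\[
\bigl(d(x)+d(x')\bigr)\bigl(d(y)+d(y')\bigr)-\bigl(d(x')-d(x)\bigr)\bigl(d(y')-d(y)\bigr).
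\]
This is at most $\sigma(G_1)\sigma(G_2)<2n$, so Theorem~\ref{thm:local} applies.
\end{proof}

For unbalanced graphs Theorem~\ref{thm:local} is much stronger than Corollary~\ref{cor:SS}. If every edge of $G_i$ has an end of degree at most $\tau_i$, then it requires only $\tau_1\Delta(G_2)+\tau_2\Delta(G_1)<n$. This allows $\sigma(G_1)\sigma(G_2)$ to be of order $n^2$.

Our tight example has $\sigma(G_1)=2$. What is the right constant when both Ore-degrees are large? It is at most $4$: if $G_2$ consists of $s$ disjoint copies of $K_t$ and $G_1$ is $K_{s+1}$ together with isolated vertices, then the graphs do not pack and $\sigma(G_1)\sigma(G_2)<4st=4n$. Our second theorem shows that $4$ is the answer.

\begin{theorem}\label{thm:asym}
For every $\eps>0$ there exists $\sigma_0$ such that the following holds. If $G_1$ and $G_2$ are $n$-vertex graphs with $\sigma(G_1),\sigma(G_2)\ge\sigma_0$ and $\sigma(G_1)\sigma(G_2)\le(4-\eps)n$, then $G_1$ and $G_2$ pack.
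\end{theorem}

As $\sigma(G_2)\le2\Delta(G_2)$, Conjecture~\ref{conj:BEC} holds with $(1-\eps)n$ in place of $n+1$ once both Ore-degrees are large. We do not prove its exact form. The special case of Theorem~\ref{thm:asym} in which both bounds come from maximum degrees is the asymptotic statement announced by Kun, and we claim no priority for that case.

We prove Theorem~\ref{thm:local} in Section~\ref{sec:local} and Theorem~\ref{thm:asym} in Section~\ref{sec:asym}. The two proofs are independent apart from the following definition, in which $X=V(G_1)$ and $Y=V(G_2)$.

\begin{defn}[Conflicts and partial packings]
Two pairs $(x,y),(z,q)\in X\times Y$ \emph{conflict} if $xz\in E(G_1)$ and $yq\in E(G_2)$. A \emph{partial packing} is a matching $M\subseteq X\times Y$ in which no two pairs conflict. For any matching $M$, we write $\ell_M(x,y)$ for the number of pairs of $M$ that conflict with $(x,y)$. The pair $(x,y)$ is \emph{free} if $\ell_M(x,y)=0$.
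\end{defn}

Thus $G_1$ and $G_2$ pack if and only if there is a partial packing of size $n$.

\section{Proof of the Local Result}\label{sec:local}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume that both graphs have edges. Let $\tau_i$ be the maximum of $\min(d(v),d(v'))$ over the edges $vv'$ of $G_i$. Let $H_i$ be the set of vertices of $G_i$ of degree greater than $\tau_i$, and note that $H_i$ is independent.

Some partial packing covers $H_1\cup H_2$. Indeed, suppose by symmetry that $|H_1|\le|H_2|$, and match $H_2$ to any set of $|H_2|$ vertices of $X$ containing $H_1$. No two of these pairs conflict, since $H_2$ is independent.

Suppose that $G_1$ and $G_2$ do not pack. Choose a partial packing $M$ covering $H_1\cup H_2$, and uncovered vertices $u\in X$ and $p\in Y$, so that $|M|$ is maximum and, subject to this, $d(u)+d(p)$ is minimum. We write $\ell$ for $\ell_M$. Note that $d(u)\le\tau_1$ and $d(p)\le\tau_2$.

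\begin{claim}\label{cl:moves}
The following hold.
\begin{enumerate}[(i)]
\item If $x\in X$ and $y\in Y$ are both uncovered, then $\ell(x,y)\ge1$.
\item If $(x,y)\in M$ does not conflict with $(u,p)$, then $\ell(u,y)+\ell(x,p)\ge1$.
\item Let $(x,y)\in M$. If $\ell(u,y)=0$ then $d(x)\ge d(u)$, and if $\ell(x,p)=0$ then $d(y)\ge d(p)$.
\end{enumerate}
\end{claim}

\begin{proof}
If (i) fails, we can add $(x,y)$ to $M$. If (ii) fails, we can replace $(x,y)$ by the two free pairs $(u,y)$ and $(x,p)$. These do not conflict with each other, because $(x,y)$ and $(u,p)$ do not. In both cases we obtain a larger partial packing that covers $H_1\cup H_2$, a contradiction.

For (iii), suppose that $\ell(u,y)=0$ and $d(x)<d(u)$. Then $x\notin H_1$. Replacing $(x,y)$ by $(u,y)$ gives a partial packing of the same size that covers $H_1\cup H_2$ and leaves $x$ and $p$ uncovered. This contradicts the minimality of $d(u)+d(p)$. The other statement is symmetric.
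\end{proof}

Let $k=\ell(u,p)$. By (i) we have $k\ge1$, so $u$ and $p$ have positive degree. Let $D_1$ be the largest degree of a vertex of $G_1$ that has a neighbor of degree at least $d(u)$. Define $D_2$ in the same way from $G_2$ and $d(p)$.

\begin{claim}\label{cl:bounds}
We have $d(u)D_2+d(p)D_1<n$, $\;d(u)\Delta(G_2)<n$ and $d(p)\Delta(G_1)<n$.
\end{claim}

\begin{proof}
Since $d(u)\le\tau_1$, some edge of $G_1$ has both ends of degree at least $d(u)$. Hence $D_1$ exists and $D_1\ge d(u)$. Take an edge $xx'$ with $d(x')=D_1$ and $d(x)\ge d(u)$. As $d(x')\ge d(u)$, the definition of $D_1$ gives $d(x)\le D_1$. Likewise $G_2$ has an edge $yy'$ with $d(p)\le d(y)\le d(y')=D_2$. The hypothesis for $xx'$ and $yy'$ yields the first inequality. The hypothesis for $xx'$ and an edge at a vertex of maximum degree in $G_2$ yields the second, and the third is symmetric.
\end{proof}

By Claim~\ref{cl:bounds} there is $\lambda\in(0,1)$ with $d(u)D_2<\lambda n$ and $d(p)D_1<(1-\lambda)n$. We give weights to the vertices $y\in Y$ and $x\in X$ by
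\[
w(y)=\begin{cases}1&\text{if }d(y)\ge d(p),\\ \lambda&\text{otherwise,}\end{cases}
\qquad
w(x)=\begin{cases}1&\text{if }d(x)\ge d(u),\\ 1-\lambda&\text{otherwise.}\end{cases}
\]
We now estimate the following sum in two ways:
\[
W=\sum_{y\in Y}\ell(u,y)w(y)+\sum_{x\in X}\ell(x,p)w(x).
\]

Let $q\in Y$. If $q$ has a neighbor of degree at least $d(p)$, then $d(q)\le D_2$. If it has none, then all its neighbors have weight $\lambda$. In either case
\[
\sum_{y\in N(q)}w(y)\le\max\bigl(D_2,\lambda\Delta(G_2)\bigr)<\frac{\lambda n}{d(u)}.
\]
The first sum in $W$ is the total of the left-hand side over the at most $d(u)$ pairs $(z,q)\in M$ with $z\in N(u)$. So it is less than $\lambda n$. Symmetrically the second sum is less than $(1-\lambda)n$. Hence $W<n$.

For the lower bound, extend $M\cup\{(u,p)\}$ arbitrarily to a perfect matching between $X$ and $Y$. Then $W$ is the sum over its $n$ pairs $(x,y)$ of
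\[
c(x,y)=\ell(u,y)w(y)+\ell(x,p)w(x).
\]
We have $c(u,p)=2k$. Set aside the $k$ pairs of $M$ that conflict with $(u,p)$, and let $(x,y)$ be one of the remaining $n-1-k$ pairs. If both $\ell(u,y)$ and $\ell(x,p)$ are positive, then $c(x,y)\ge\lambda+(1-\lambda)=1$. Otherwise, say $\ell(x,p)=0$. Then $(x,y)\in M$ by Claim~\ref{cl:moves}(i), so $\ell(u,y)\ge1$ by (ii) and $w(y)=1$ by (iii). Again $c(x,y)\ge1$. Therefore $W\ge2k+(n-1-k)\ge n$, a contradiction.
\end{proof}

\section{Proof of the Asymptotic Result}\label{sec:asym}

We prove Theorem~\ref{thm:asym} in two parts. We first build a random-like partial packing that covers almost all vertices, and then insert the remaining ones. The first part proceeds in small rounds, as in R\"odl's nibble~\cite{Rodl}. The second uses reserved vertices, much like the buffers of the blow-up lemma~\cite{KSS}, and cyclic exchanges of three vertices as in~\cite{KKY}.

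We use three standard tools (see~\cite{AS}).
\begin{itemize}
\item \emph{The local lemma.} If each of finitely many events has probability at most $p$ and is mutually independent of all but $D$ of the others, and $ep(D+1)\le1$, then with positive probability none occurs.
\item \emph{Azuma's inequality.} A sum of $m$ martingale differences, each at most $c$ in absolute value, exceeds $t$ in absolute value with probability at most $2\exp(-t^2/(2mc^2))$.
\item \emph{The regularity lemma.} For each $\eta>0$, each side of a bipartite graph with large sides has an equitable partition into a number of parts bounded in terms of $\eta$, such that all but an $\eta$-fraction of the pairs of parts are regular. Here a pair $(U',V')$ of density $\varrho$ is \emph{regular} if $\bigl|e(A,C)-\varrho|A||C|\bigr|\le\eta|U'||V'|$ for all $A\subseteq U'$ and $C\subseteq V'$.
\end{itemize}

Suppose that Theorem~\ref{thm:asym} fails. After rescaling $\eps\in(0,1)$, there is a sequence of pairs $(G_1,G_2)$ that do not pack, with
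\[
a:=\sigma(G_1)/2\to\infty,\qquad b:=\sigma(G_2)/2\to\infty,\qquad ab\le(1-\eps)n.
\]
Asymptotic notation refers to this sequence and is uniform over all vertices and sets. We pass to subsequences freely. Note that $a,b=o(n)$. Whatever we define or prove for one graph applies also to the other, with $a$ and $b$ interchanged.

We write $d(v,A)=|N(v)\cap A|$, $\vol(A)=\sum_{v\in A}d(v)$ and $\ell_M(A,C)=\sum_{x\in A,y\in C}\ell_M(x,y)$. A vertex $x\in X$ is \emph{low} if $d(x)\le a$ and \emph{high} otherwise. The high vertices are independent, and counting the edges that leave them shows that there are at most $n/2$ of them. Every pair conflicts with at most $4ab\le4n$ pairs.

A pair $(x,y)$ is \emph{heavy} if $d(x)/a+d(y)/b>2$. Adding the Ore-degree conditions of the two graphs shows that \emph{two heavy pairs never conflict}. Every other pair satisfies $d(x)d(y)\le ab$. This is the form that the trade-off $d(\sigma-d)\le\sigma^2/4$ takes in this section.

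The \emph{test functions} are the functions $f=d(\cdot,A)/a$ on $X$ for $A\subseteq X$, and $g=d(\cdot,C)/b$ on $Y$ for $C\subseteq Y$. Their values lie in $[0,2]$. We write $\bar f(U)$ for the average of $f$ over $U$. Our first lemma performs one round.

\begin{lemma}\label{lem:round}
Let $U\subseteq X$ and $V\subseteq Y$ have size $\Omega(n)$, and let $1\le m\le\frac12\min(|U|,|V|)$. Suppose that $\Gamma\subseteq U\times V$ satisfies $|\Gamma\cap(A\times C)|\ge\frac\eps2|A||C|-o(n^2)$ for all $A\subseteq U$ and $C\subseteq V$. Then $\Gamma$ contains a matching $P$ of size $m$ such that, for all test functions $f$ and $g$,
\begin{enumerate}[(i)]
\item $\sum_{(x,y)\in P}f(x)g(y)=m\bar f(U)\bar g(V)+o(n)$;
\item the averages of $f$ and $g$ over the uncovered parts of $U$ and $V$ are $\bar f(U)+o(1)$ and $\bar g(V)+o(1)$;
\item there are at most $70m^2n/(\eps|U||V|)$ conflicts within $P$.
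\end{enumerate}
\end{lemma}

\begin{proof}
We first reduce the number of test functions. Given $f=d(\cdot,A)/a$, form $A'$ by keeping each vertex of $A$ independently with probability $a^{-1/2}$. The variable $a^{-1/2}d(x,A')$ has mean $f(x)$ and variance at most $2a^{-1/2}$. By Markov's inequality, some $A'$ has $|A'|\le3a^{-1/2}n$ and makes $\min(2,a^{-1/2}d(\cdot,A'))$ lie within $\ell^1$-distance $o(n)$ of $f$. There are only $e^{o(n)}$ sets of this size. So it suffices to prove (i) and (ii) for fixed families of $e^{o(n)}$ functions with values in $[0,2]$.

Apply the regularity lemma to $\Gamma$ with a fixed $\eta$. By hypothesis, every pair of parts has density at least $\eps/4$. On the edges of a regular pair let $\omega$ be the reciprocal of its density, and let $\omega=0$ elsewhere. Then $\omega$ sums to $|A||C|+O(\eta n^2/\eps)$ on every $A\times C\subseteq U\times V$. Letting $\eta\to0$ slowly, we obtain $\omega:U\times V\to[0,4/\eps]$, supported on $\Gamma$, for which this error is $o(n^2)$.

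Choose the pairs of $P$ one at a time. If $U_j$ and $V_j$ are the uncovered sets after $j$ steps, choose the next pair $(x,y)$ from $U_j\times V_j$ with probability proportional to $\omega$. Splitting $f$ and $g$ into level sets shows that the conditional expectation of $f(x)g(y)$ is $\bar f(U_j)\bar g(V_j)+o(1)$, and that of $f(x)$ is $\bar f(U_j)+o(1)$. Hence
\[
\bar f(U_{j+1})-\bar f(U_j)=\frac{\bar f(U_j)-f(x)}{|U_j|-1}
\]
is $O(1/n)$ and has conditional mean $o(1/n)$. Fix $\zeta>0$. By Azuma's inequality, with probability $1-e^{-\Omega(n)}$ all the $\bar f(U_j)$ are within $\zeta$ of $\bar f(U)$, and similarly for $g$. With the same probability, the sum in (i) is within $\zeta n$ of $\sum_{j<m}\bar f(U_j)\bar g(V_j)$. Taking a union bound and letting $\zeta\to0$ slowly, we find that (i) and (ii) hold with probability $1-o(1)$.

At each step, any given pair is chosen with probability at most $17/(\eps|U||V|)$. So the expected number of conflicts is at most $\binom m2\cdot4n\cdot17/(\eps|U||V|)$, and (iii) holds with probability at least $1/2$.
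\end{proof}

Next we divide the vertices into classes. Let $\kappa=\eps/40$. Among all sets of $\lfloor\kappa n\rfloor$ low vertices of $Y$, let $Y_0$ span the fewest edges. We call $Y_0$ the \emph{core} of $Y$, and $X_0$ denotes the core of $X$. Put $\theta=\max_{y\in Y_0}d(y,Y_0)$. Every low vertex $y\notin Y_0$ has $d(y,Y_0)\ge\theta$, as otherwise an exchange would make $Y_0$ sparser. There are at least $n/4$ such vertices and $\vol(Y_0)\le\kappa nb$, so $\theta\le4\kappa b$. Let $h_{Y_0}$ equal $\theta$ on $Y_0$ and $d(\cdot,Y_0)$ elsewhere. Then
\begin{equation}\label{eq:core}
h_{Y_0}\ge d(\cdot,Y_0),\qquad h_{Y_0}(y)\ge\theta\text{ for all low }y,\qquad\sum_{y\in Y}h_{Y_0}(y)\le(1+4\kappa)b|Y_0|.
\end{equation}

We regard the core as the only \emph{class of level $0$}, and set $\mu_0=\kappa/2$. For $i=1,2,3$ in turn, we partition $Y$ into a bounded number of \emph{classes of level $i$}, and put $h_T=d(\cdot,T)$ for each such class $T$. The first partition refines the partition into $Y_0$, the other low vertices and the high vertices, and degrees within each of its classes differ by at most $\kappa b$. Each later partition refines the previous one. Moreover, we require that
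\begin{equation}\label{eq:vary}
\text{if $T$ has level $i-1$, then $h_T$ varies by at most $\kappa\mu_{i-1}b$ on each class of level $i$.}
\end{equation}
Such partitions are obtained by rounding the values of these functions. Once level $i$ is built in both graphs, we pass to a subsequence along which the number of classes is constant and $|T|/n$ tends to a limit $p_T$ for each class $T$. We call $T$ \emph{large} if $p_T>0$. We then choose a positive constant $\mu_i<\mu_{i-1}$ smaller than $p_T$ for all large classes $T$ of level $i$ in either graph. Finally, put $\rho=\rho_1=\kappa\mu_2$ and $\rho_0=1-\rho$.

\begin{lemma}\label{lem:labels}
We can assign to each $x\in X$ a large class $t(x)\subseteq Y$ of level $3$ and a mark $s(x)\in\{0,1\}$ so that the following holds. For all classes $S\subseteq X$ and $T\subseteq Y$ of level $3$ with $T$ large, and for $i\in\{0,1\}$, the set $S(T,i)=\{x\in S:t(x)=T,\ s(x)=i\}$ satisfies
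\[
|S(T,i)|=p_T\rho_i|S|+o(n)\qquad\text{and}\qquad d(v,S(T,i))=p_T\rho_i\,d(v,S)+o(a)\quad\text{for all }v\in X.
\]
\end{lemma}

\begin{proof}
Give each vertex the label $(T,i)$ with probability $p_T\rho_i$, independently. Cut each class $S$ into blocks of size $\lceil a\rceil$ and at most one smaller block. Consider these blocks and the sets $N(v)\cap S$. Each has at most $2a$ vertices, and each vertex lies in at most $2a+1$ of them. The probability that some label count in a given set differs from its mean by more than $a^{2/3}$ is $O(\exp(-a^{1/3}/4))$. This event is mutually independent of all but $O(a^2)$ of the others. By the local lemma none of the events need occur, and both estimates follow.
\end{proof}

Fix such labels in both graphs. We call $t(v)$ the \emph{target} of $v$, and call $v$ \emph{spare} if $s(v)=1$. A \emph{type} is a pair $(S,T)$ of classes of level $3$ with $S\subseteq X$ and $T\subseteq Y$. The type of a vertex consists of its own class and its target. A type is \emph{heavy} if all pairs in $S\times T$ are heavy, and \emph{light} otherwise.

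Suppose that $(S,T)$ is light, and that $x$ and $y$ lie in the classes of level $1$ containing $S$ and $T$. Then $d(x)/a+d(y)/b\le2+2\kappa$, and hence
\begin{equation}\label{eq:light}
d(x)d(y)\le(1+\kappa)^2ab\le(1-0.9\eps)n.
\end{equation}
For large $S$ and $T$, the set $S(T,i)\times T(S,i)$ is a \emph{cell}, which is heavy or light according to its type. Both of its sides have size $p_Sp_T\rho_in+o(n)$. The sides of the cells are disjoint and cover all but $o(n)$ vertices.

\begin{lemma}\label{lem:almost}
For every fixed $\delta>0$ there is a partial packing $M_0$ of size at least $(1-\delta)n$, all of whose pairs lie in cells, such that
\begin{equation}\label{eq:links}
\ell_{M_0}(A,C)\le\frac{\vol(A)\vol(C)}n+o(n^2)\qquad\text{for all }A\subseteq X,\ C\subseteq Y.
\end{equation}
\end{lemma}

\begin{proof}
Fix small constants $\delta'$ and $\gamma<\delta'/2$. We treat the cells one at a time, starting with the heavy ones. While the uncovered parts $U$ and $V$ of the sides of the current cell both have at least $\delta'n$ vertices, we add $\lfloor\gamma n\rfloor$ pairs by Lemma~\ref{lem:round}. In a heavy cell we take $\Gamma=U\times V$. In a light cell we let $\Gamma$ consist of the pairs of $U\times V$ that are free with respect to the matching $P$ chosen so far. There are at most $2/\gamma$ rounds.

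We check that Lemma~\ref{lem:round} applies in light cells. Let $f=d(\cdot,A)/a$ and $g=d(\cdot,C)/b$. The sum of $f$ over a set $B$ is $\sum_{v\in A}d(v,B)/a$. So by Lemma~\ref{lem:labels}, the averages of $f$ and $g$ over the sides of a cell of type $(S,T)$ are $\bar f(S)+o(1)$ and $\bar g(T)+o(1)$. Parts (i) and (ii) of Lemma~\ref{lem:round}, applied to the earlier rounds, give
\[
\sum_{(x,y)\in P}f(x)g(y)\le\sum_{S,T\text{ large}}p_Sp_Tn\,\bar f(S)\bar g(T)+o(n)=n\bar f(X)\bar g(Y)+o(n).
\]
Multiplying by $ab$ shows that $P$ satisfies~\eqref{eq:links}. If $A\times C$ lies in a light cell, then~\eqref{eq:light} gives $\ell_P(A,C)\le(1-0.9\eps)|A||C|+o(n^2)$. Thus $\Gamma$ is dense enough.

For the same reason the final matching satisfies~\eqref{eq:links}. Heavy pairs do not conflict with each other, and the pairs chosen in light cells do not conflict with pairs from earlier rounds. So by Lemma~\ref{lem:round}(iii) there are at most $140\gamma n/(\eps\delta'^2)$ conflicts. Delete one pair from each to obtain $M_0$. If first $\delta'$ and then $\gamma$ are chosen small enough, then $|M_0|\ge(1-\delta)n$.
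\end{proof}

It remains to insert the uncovered vertices.

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
For a large class $T\subseteq Y$ of any level, let $T^*$ be the set of spare vertices of $T$ whose target consists of low vertices. Let $\beta\ge1/2$ be the sum of $p_S$ over the low classes $S\subseteq X$ of level $3$. By Lemma~\ref{lem:labels},
\begin{equation}\label{eq:star}
|T^*|=\beta\rho|T|+o(n)\qquad\text{and}\qquad d(y,T^*)=\beta\rho\,d(y,T)+o(b)\quad\text{for all }y\in Y.
\end{equation}
Choose a constant $c>0$ such that all these sets, in both graphs, have at least $cn$ vertices. Let $\delta$ be small in terms of $c$ and $\eps$, and take $M_0$ from Lemma~\ref{lem:almost}.

We modify a partial packing $M$, starting from $M_0$. A pair of $M_0$ is \emph{original} until it is removed. A vertex of $T^*$ is \emph{available} if it lies in an original pair. Its partner is then low and spare.

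We give each vertex a \emph{rank}. Low spare vertices have rank $3$. Any other vertex, of type $(S,T)$ say, has
\begin{itemize}
\item rank $0$ if $(S,T)$ is heavy;
\item rank $1$ if $(S,T)$ is light and $T$ is high;
\item rank $2$ if $(S,T)$ is light and $S$ is high;
\item rank $3$ if $S$ and $T$ are both low.
\end{itemize}
These cases are exclusive, as a type with two high classes is heavy and a type with two low classes is light. The \emph{home} of a vertex of rank $j\le2$ is the class of level $3-j$ containing its target. The home of a vertex of rank $3$ is the core of the other graph. In Stage $j$, for $j=0,1,2,3$, we match every uncovered vertex of rank $j$ to an available vertex of $T^*$, where $T$ is its home. We describe the steps for vertices of $X$.

As will be clear from the description, Stage $0$ has at most $2\delta n$ steps, each removing at most $1+8/c$ pairs. A step of Stage $1$ or $2$ replaces an uncovered vertex of rank $1$ or $2$ by one of rank $3$. A step of Stage $3$ increases $|M|$. So only $O(\delta n)$ pairs are ever added or removed, with a constant depending only on $c$. We may therefore assume that at all times fewer than $\eps cn/4$ vertices of each graph lie outside original pairs.

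\medskip\noindent{\bf Stage 0.} Let $x$ be uncovered, of rank $0$ and with home $T$. Since $\sum_y\ell_M(x,y)\le4n$, some available $y\in T^*$ has $\ell_M(x,y)\le8/c$. Remove the pair containing $y$ and all pairs that conflict with $(x,y)$, and add $(x,y)$. The pair $(x,y)$ is heavy, as are all pairs added before it. So the conflicting pairs were original pairs in light cells. The former partner of $y$ has rank $3$. Hence no vertex of rank $0$ becomes uncovered.

\medskip
In the later stages we remove only pairs of spare vertices, and we rely on the following claim. Observe that a covered vertex that is not spare either lies in an original pair, or was matched into its home during the stage given by its rank.

\begin{claim}\label{cl:room}
At any time in Stage $j\ge1$, if $x$ is uncovered, of rank $j$ and with home $T$, then $(x,y)$ is free for at least $\eps cn/4$ available vertices $y\in T^*$.
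\end{claim}

\begin{proof}
Let $\varphi(z)$ denote the partner of a covered vertex $z$, and put $\xi=\kappa\mu_{3-j}$. We first show that every covered neighbor $z$ of $x$ that is not spare satisfies
\begin{equation}\label{eq:faithful}
d(\varphi(z),T)\le\min_{y\in t(z)}h_T(y)+\xi b.
\end{equation}
If $z$ lies in an original pair or was matched in an earlier stage, then $\varphi(z)$ lies in the class of level $4-j$ containing $t(z)$. In this case~\eqref{eq:faithful} follows from~\eqref{eq:vary}. So suppose that $z$ was matched in Stage $j$, and hence has rank $j$.

If $j=3$, then $T=Y_0$, the class $t(z)$ is low and $\varphi(z)\in Y_0$. Thus $d(\varphi(z),T)\le\theta$, and~\eqref{eq:faithful} follows from~\eqref{eq:core}. If $j\in\{1,2\}$, then in each graph either all vertices of rank $j$ are high or all have high homes. The first alternative is excluded here, as $x$ and $z$ are adjacent. In the second, $\varphi(z)$ and all vertices of $T$ are high, so $d(\varphi(z),T)=0$. This proves~\eqref{eq:faithful}.

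By Lemma~\ref{lem:labels}, the vertex $x$ has $p_{T'}d(x)+o(a)$ neighbors with target $T'$, and at most $2\rho a+o(a)$ spare neighbors. Each of the latter contributes at most $2b$ to the next sum. Summing over the covered neighbors $z$ of $x$, we obtain
\[
\sum_zd(\varphi(z),T)\le\frac{d(x)}n\sum_{y\in Y}h_T(y)+(2\xi+4\rho)ab+o(n).
\]
The first term on the right is at most $(1-0.9\eps)|T|$. For $j\le2$ this follows from~\eqref{eq:light}, since $\sum_yh_T(y)=\vol(T)$. For $j=3$ it follows from~\eqref{eq:core}, since $x$ is low. The second term is at most $6\kappa|T|$, because $|T|\ge\mu_{3-j}n$ and $\rho\le\xi$. Now~\eqref{eq:star} gives
\[
\sum_{y\in T^*}\ell_M(x,y)=\sum_zd(\varphi(z),T^*)\le\left(1-\tfrac34\eps\right)|T^*|+o(n).
\]
So $(x,y)$ is free for at least $\eps cn/2$ vertices $y\in T^*$, and fewer than $\eps cn/4$ of these are unavailable.
\end{proof}

\noindent{\bf Stages 1 and 2.} Given an uncovered vertex $x$ of the current rank, choose $y$ as in Claim~\ref{cl:room}, remove the pair containing $y$, and add $(x,y)$. The former partner of $y$ has rank $3$.

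\medskip\noindent{\bf Stage 3.} All uncovered vertices now have rank $3$. If $|M|<n$, take uncovered vertices $x\in X$ and $y\in Y$. Let $A$ be the set of partners of the available $q\in Y_0^*$ for which $(x,q)$ is free. Let $C$ be the set of partners of the available $z'\in X_0^*$ for which $(z',y)$ is free. By Claim~\ref{cl:room}, both sets have at least $\eps cn/4$ vertices. All these vertices are low, and each pair of $M\setminus M_0$ conflicts with at most $4n$ pairs. So~\eqref{eq:links} and the choice of $\delta$ give
\[
\ell_M(A,C)\le(1-\eps)|A||C|+O(\delta n^2)+o(n^2)\le(1-\eps/2)|A||C|.
\]
Hence $A\times C$ contains $\Omega(n^2)$ free pairs $(z,q')$. For such a pair, let $q$ be the partner of $z$ and let $z'$ be the partner of $q'$. Since $a=o(n)$, for all but $o(n^2)$ choices the vertices $x,z,z'$ are distinct and pairwise nonadjacent. Make such a choice, and replace $(z,q)$ and $(z',q')$ by
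\[
(x,q),\qquad(z,q'),\qquad(z',y).
\]
These three pairs are free and do not conflict with each other, so we obtain a larger partial packing. Moreover $x$ and $y$ are matched into their homes, and $z,q,z',q'$ are spare. Thus Claim~\ref{cl:room} continues to apply.

When Stage $3$ ends we have $|M|=n$. So $G_1$ and $G_2$ pack, contrary to the choice of our sequence.
\end{proof}

\end{document}
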